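# The O(k) approximation for k-anonymity is essentially optimal

Claude

*Autonomous unpublished manuscript*

## Abstract

The best known polynomial-time algorithm for k-anonymizing a table with the fewest suppressed cells has approximation ratio O(k). The best known lower bound was APX-hardness. We prove that ratio $k^{1-\varepsilon}$ is impossible for every $\varepsilon>0$, even on binary tables, unless W[1] has randomized fixed-parameter algorithms. Under the same assumption we rule out ratio $k^{1-\varepsilon}$ for Minimum k-Union and Densest k-Subgraph. For Densest k-Subgraph, such a bound was known under an average-case planted-clique hypothesis. We also show that k-anonymity has no constant-factor approximation unless P = NP.

## 1. Introduction

In **k-Anonymity** we are given a table and an integer $k$. We must replace as few cells as possible by $*$ so that every row becomes identical to at least $k-1$ others. Equivalently, we partition the rows into groups of size at least $k$, and each row pays the number of columns that are not constant on its group.

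Du, Eppstein, Goodrich and Lueker [1] studied single-attribute anonymization with a min-max objective. They closed by asking how well multi-attribute anonymization can be approximated in polynomial time. We answer this for the standard suppression objective. Our tables are binary, so the results also cover cell-wise generalization, which coincides with suppression on binary attributes.

### Previous results

Meyerson and Williams [2] proved NP-hardness, gave an $O(k\log k)$ approximation for constant $k$, and asked whether a ratio independent of $k$ is possible. Aggarwal et al. [3] obtained ratio $O(k)$ in polynomial time. Park and Shim [4] and Gionis and Tassa [5] obtained ratio $O(\log k)$, in time exponential in $k$ or in the number of columns.

The problem is APX-hard [6, 7, 8]. Chakaravarthy, Pandit and Sabharwal [8] gave the explicit factor $6238/6237$ and posed the problem of breaking the $O(k)$ barrier. I know of no earlier superconstant lower bound.

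We also treat three related problems.

- **Minimum k-Union:** choose $k$ sets from a list so that their union is smallest.
- **Densest k-Subgraph:** choose $k$ vertices spanning the most edges.
- **Smallest k-Edge Subgraph:** choose the fewest vertices spanning $k$ edges.

Trivial algorithms have ratios $k$, $O(k)$ and $O(\sqrt k)$, respectively. For Densest k-Subgraph, ratio $k^{o(1)}$ was ruled out under Gap-ETH [9]. Manurangsi, Rubinstein and Schramm [10] ruled out $o(k)$, and $o(\sqrt k)$ for Smallest k-Edge Subgraph, under their average-case Strongish Planted Clique Hypothesis. These bounds hold even in time $f(k)\cdot\mathrm{poly}$.

Manurangsi [11] proved hardness of Densest k-Subgraph within a factor almost polynomial in the graph size, under ETH and later under a weakening of it. ETH, and hence Gap-ETH, has recently been reported false; see [12]. NP-hardness for some constant factor has been derived from a recent preprint on sparsest cut [13].

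### New results

**Assumption (W).** No bounded-error randomized algorithm decides whether an $n$-vertex graph has a $\kappa$-clique in time $f(\kappa)\,n^{O(1)}$, for any computable $f$.

This is W[1] ≠ FPT for randomized algorithms.

**Theorem 1.** Assume (W). For every $\varepsilon>0$, no polynomial-time algorithm approximates k-Anonymity within $k^{1-\varepsilon}$, even on binary tables. The same holds for Minimum k-Union.

**Theorem 2.** Assume (W). For every $\varepsilon>0$, no polynomial-time algorithm approximates Densest k-Subgraph within $k^{1-\varepsilon}$, or Smallest k-Edge Subgraph within $k^{1/2-\varepsilon}$.

**Theorem 3.** For every constant $\alpha$, approximating k-Anonymity on binary tables within $\alpha$ is NP-hard, even when $k$ is bounded by a constant depending only on $\alpha$.

All exponents in Theorems 1 and 2 are optimal. In their instances $k$ is polylogarithmic in $n$, so the proofs also exclude time $2^{k^\delta}\cdot\mathrm{poly}$ for some $\delta=\delta(\varepsilon)>0$. They do not exclude time $f(k)\cdot\mathrm{poly}$ for arbitrary $f$. The proofs of these two theorems are self-contained and do not use the PCP theorem.

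### Method and credit

We construct a hypergraph whose vertices are pieces of a locally checkable proof and whose edges are accepting views. There are three obstacles.

1. *Size.* A view may have only $O(\log n)$ bits, and our sampling argument needs the whole proof to be only slightly longer. We give a proof for Clique of length at most $(\log n)^{1.1}$. It uses the classical batching of polynomial evaluations along a curve [14], subspace polynomials as in [15], and row-versus-column checks as in [16].

2. *Concentration.* A vertex set could contain many edges by giving many different answers at a few locations. The main new ingredient, the *anchor graph* of Section 6, prevents this. It draws on birthday repetition [11], randomized graph products [17] and Lin's threshold graphs [18].

3. *Covering.* Anonymization must place every row in a cheap group, so one dense subhypergraph is not enough. We make the proof perfectly zero-knowledge, following Feige and Kilian's approach to chromatic number [19].

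## 2. The gap theorem

Fix an integer $C\ge100$. Let $G$ be an $n$-vertex graph and let $\kappa\ge2$. Call $(G,\kappa)$ a YES instance if $G$ has a $\kappa$-clique, and a NO instance otherwise. Logarithms are binary.

Let $h$ be the least power of two with $h^{57}\log h\ge\log n$. Put
$$b=h^{57}\log h=\Theta(\log n),\qquad L=h^C,\qquad r=2h^{36}.$$

Constants in $O(\cdot)$ depend on $C$ but **not** on $\kappa$. We assume that $n$ exceeds a suitable computable function of $\kappa$ and $C$; smaller instances are solved by brute force. "With high probability" means with probability $1-o(1)$ as $n\to\infty$. Sampling probabilities are implemented with negligible rounding error.

**Theorem 4.** There are a constant $T=T(C)$ and a randomized $2^{O(b)}$-time algorithm that outputs an integer $D\ge1$ and a hypergraph $(V,\mathcal F)$. Edges have size at most $T$ and may be repeated. With high probability:

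- **YES case.** $|\mathcal F|\ge D$, and there is a random set $U\subseteq V$, always of size at most $r$, that contains each edge with probability at least $D/|\mathcal F|$.
- **NO case.** Every set of at most $L$ vertices contains at most $D/L$ edges.

The running time is polynomial in $n$, with exponent independent of $\kappa$. In particular, $|V|,|\mathcal F|\le2^{O(b)}$.

We repeatedly use two Chernoff bounds. A binomial variable of mean $\mu$ is at least $a$ with probability at most $(e\mu/a)^a$. If $\mu\ge4a$, it is below $a$ with probability at most $e^{-a}$.

## 3. Theorems 1 and 2 from the gap theorem

Run the algorithm of Theorem 4. If $|\mathcal F|<D$, answer NO. Otherwise let $J=\lceil|\mathcal F|/D\rceil\le2|\mathcal F|/D$.

### Proof of Theorem 1

Put $k=Lh^{58}$. Sample $N=kJ$ edges uniformly and independently. Their indicator vectors in $\{0,1\}^V$ are the rows of the table.

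**NO case.** The number of sampled edges inside a fixed set of size at most $L$ has mean at most $2k/L$. It reaches $k$ with probability at most $2^{-k}$. There are $2^{O(bL)}=2^{o(k)}$ such sets. So, with high probability, any $k$ sampled edges have union larger than $L$. At most $T$ columns are all ones on a group, so every solution costs at least $N(L-T)\ge NL/2$.

**YES case.** Take $Jh^{58}$ independent copies of $U$. A given edge lies in none of them with probability at most $\exp(-h^{58})<1/|\mathcal F|$. Hence there are $Jh^{58}$ sets of size at most $r$ such that every edge lies in one of them.

Assign each row to such a set, sort the rows by their sets, and cut the list into $J$ consecutive groups of size $k$. At most $J+Jh^{58}$ pairs (group, assigned set) occur. The sizes of the groups' unions therefore sum to at most $2Jh^{58}r=4Jh^{94}$. The cost is at most $4Nh^{94}$, and some group has union of size at most $4h^{94}$.

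For both problems the gap is at least $L/(8h^{94})=k/(8h^{152})$. Since $k=h^{C+58}$, this exceeds $k^{1-\varepsilon}$ when $C\ge153/\varepsilon$. An approximation algorithm would thus contradict (W). ∎

### Proof of Theorem 2

Put $k=L/h$, $k_0=h^{94}$ and $\Delta=h^{95}$. Let $\Gamma$ be the least power of $2^r$ that is at least $n|V|$. Then $\Gamma=2^{O(b)}$. Build a bipartite graph as follows.

- The left vertices are $2kJ$ independent uniform edges of $\mathcal F$.
- The right vertices are $2k\Gamma$ independent random subsets of $V$. Each includes each element independently with probability $\Gamma^{-1/r}$.
- A left vertex is adjacent to the right vertices that contain it.

**YES case.** Some set $U$ of size at most $r$ contains at least $D$ edges. In expectation, at least $2k$ left vertices lie inside $U$ and at least $2k$ right vertices contain $U$. With high probability the graph contains $K_{k,k}$.

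**NO case.** With high probability the following two statements hold.

(i) *Any $k_0$ left vertices have union larger than $2r$.* A fixed set of size at most $2r$ contains at most $4k/L\le1$ left vertices in expectation. So the failure probability is at most $2^{O(rb)}2^{-k_0}=o(1)$.

(ii) *For $1\le j\le k^2$, no set $U_0\subseteq V$ of size at most $j$ shares at least $2r$ elements with each of $j$ right vertices.* For a given $j$, the failure probability is at most
$$|V|^j\,\bigl(2k\Gamma\cdot j^{2r}\Gamma^{-2}\bigr)^j\le\bigl(2k^{4r+1}/n\bigr)^j\le n^{-j/2}.$$

Suppose a subgraph on at most $k^2$ vertices has minimum degree at least $\Delta$. Let it have $a$ left vertices and right degrees $d_1\ge d_2\ge\cdots$. These degrees sum to at least $\Delta a$. By the bound on harmonic sums, some $j$ satisfies $jd_j\ge\Delta a/(1+2\ln k)$.

Keep each of its left vertices with probability $4k_0/d_j$. By the Chernoff and Markov inequalities, there is an outcome in which each of the first $j$ right vertices keeps at least $k_0$ neighbours and the number of kept vertices is at most
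$$8k_0a/d_j\le8k_0(1+2\ln k)\,j/\Delta\le j/T.$$
Their union $U_0$ has size at most $j$. By (i), it contradicts (ii).

Consequently, any $i\le k^2$ vertices span at most $i\Delta$ edges. So $2k$ vertices span at most $2k\Delta$ edges, and spanning $k^2$ edges requires at least $k^2/\Delta$ vertices. This gives gap $k/(2h^{95})$ for Densest Subgraph with parameter $2k$, and for Smallest Edge Subgraph with parameter $k^2$. Taking $C$ large finishes the proof. ∎

Sections 4–7 prove Theorem 4. They use the constants
$$d=2C+59,\qquad c=(20d+2)C+59,\qquad w=(20d+c+4)C+69,$$
and $T=20d+c+w$.

## 4. A short linear proof for Clique

Put $u=h^3$ and $m=h^{57}$. Let $F$ be the field of order $q=h^{60}$. Write $F=F_1\oplus\dots\oplus F_{20}$, where each $F_i$ is an $\mathbb F_2$-subspace of size $u$. Let $\tau_i$ denote the $i$-th component of $\tau\in F$. The subspace polynomial
$$g_i(\xi)=\prod_{\tau:\ \tau_i=0}(\xi-\tau)$$
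has degree $m$ and is additive. Hence $g_i(\tau)=g_i(\tau_i)$.

Fix an $\mathbb F_2$-subspace $H\subset F$ of size $h$, and identify the vertices of $G$ with distinct points of $H^m$. Let $P$ be the polynomial in $2m$ variables, of individual degrees below $h$, that equals 0 on adjacent pairs and 1 on the rest of $H^{2m}$. Its values on $F^{2m}$ can be tabulated in time $2^{O(b)}$.

Put $\lambda=\kappa(\kappa-1)$. Choose $\mathbb F_2$-independent elements $\theta_{jj'}\in F$, one for each ordered pair of distinct $j,j'\in[\kappa]$. Let $Z(\xi)=\prod(\xi-\theta_{jj'})$.

Let $\mathcal C$ be the $\mathbb F_2$-vector space of tuples $(y,y',R_1,\dots,R_{20})$ of univariate polynomials over $F$ such that:

- $y$ and $y'$ have the additive form $\sum_{0\le j<\lambda+20d}a_j\xi^{2^j}$;
- there are $x_1,\dots,x_\kappa\in H$ with $y(\theta_{jj'})=x_j$ and $y'(\theta_{jj'})=x_{j'}$ for all $j\ne j'$;
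- each $R_i$ has degree below $h^2$.

Then $\dim\mathcal C\le(2\lambda+40d+20h^2)\log q\le u$.

A **slice index** is a pair $\rho=(i,a)$ with $a\in F_i$. There are $20u$ of them. Each defines a linear map $\varphi_\rho:\mathcal C\to F^3$ by
$$\varphi_{(i,a)}(y,y',R_1,\dots,R_{20})=\bigl(y(a),\,y'(a),\,R_i(g_i(a))\bigr).$$

A **message** is an element $M\in\mathcal C^m$, with components indexed by $0\le\mu<m$. It defines additive maps $\mathbf y,\mathbf y':F\to F^m$ and polynomials
$$\hat R_i(\xi)=\sum_{\mu<m}\xi^\mu R_{i,\mu}(g_i(\xi)).$$
Every polynomial of degree below $mh^2$ has exactly one such representation, because the polynomials $\xi^\mu g_i^j$ have distinct degrees.

The **slice** $\varphi_\rho(M)\in(F^3)^m$ is defined componentwise. By Vandermonde interpolation, specifying slice $(i,a)$ is equivalent to specifying $\mathbf y(a)$, $\mathbf y'(a)$, and the values of $\hat R_i$ at the $m$ points $\tau$ with $\tau_i=a$. Thus the twenty slices $(i,\tau_i)$ suffice to perform **test** $\tau$:
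$$Z(\tau)\sum_i\hat R_i(\tau)=P\Bigl(\sum_i\mathbf y(\tau_i),\ \sum_i\mathbf y'(\tau_i)\Bigr).$$

A **pattern** is an array $(a_{ij})_{i\le20,\,j\le d}$ with $a_{ij}\in F_i$. It reads the slices $(i,a_{ij})$. Values for these slices are **accepted** if they pass every test $\tau$ with $\tau_i\in\{a_{i1},\dots,a_{id}\}$ for all $i$.

A pattern is **generic** if the $a_{ij}$ and the $\theta_{jj'}$ together are $\mathbb F_2$-independent. A random pattern fails this with probability at most $20d\cdot2^{\lambda+20d}/u\le1/2$.

**Lemma 5.**

(a) In the NO case, every message is accepted on at most $(2/h)^du^{20d}$ patterns.

(b) In the YES case, there is a random message whose slices on each generic pattern are uniformly distributed over all accepted values.

*Proof.* For every message, $P(\mathbf y,\mathbf y')$ has degree at most $2mh\cdot2^{\lambda+20d}<mh^2$.

(a) The message determines $\mathbf x_1,\dots,\mathbf x_\kappa\in H^m$. Some $j\ne j'$ has $P(\mathbf x_j,\mathbf x_{j'})\ne0$, so $Z\sum_i\hat R_i-P(\mathbf y,\mathbf y')$ is nonzero at $\theta_{jj'}$. Its degree is at most $2mh^2$, so at most a fraction $2mh^2/q=2/h$ of the tests pass. A random pattern performs the $d$ independent uniform tests $\sum_ia_{ij}$, $j\in[d]$.

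(b) Fix a clique $\mathbf x_1,\dots,\mathbf x_\kappa$. Choose $\mathbf y,\mathbf y'$ uniformly subject to $\mathbf y(\theta_{jj'})=\mathbf x_j$ and $\mathbf y'(\theta_{jj'})=\mathbf x_{j'}$. This is possible because evaluation at $\lambda+20d$ independent points is a bijection on our additive polynomials: a polynomial in its kernel has $2^{\lambda+20d}$ roots and is therefore zero. For the same reason, the values $\mathbf y(a_{ij}),\mathbf y'(a_{ij})$ on a generic pattern are jointly uniform.

The quotient $R=P(\mathbf y,\mathbf y')/Z$ is a polynomial. Choose the $\hat R_i$ uniformly, of degree below $mh^2$, subject to $\sum_i\hat R_i=R$.

Fix a generic pattern and condition on $\mathbf y,\mathbf y'$. The slices involve values at no more than $20dm\le mh^2$ points $\tau$. At these points the vectors $(\hat R_i(\tau))_{i\le20}$ are independent, and each is uniform subject to having sum $R(\tau)$.

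At an untested point, at most nineteen entries are read, and these are uniform. At a tested point, all twenty are read. There $Z(\tau)\ne0$ by genericity, so the condition on the sum is exactly the test. The values read are therefore uniform over the accepted completions of the $\mathbf y,\mathbf y'$ values. The number of completions does not depend on those values, which proves (b). ∎

## 5. Encoding the message

Let $E$ be a field of characteristic two with $|E|\ge5s$. Fix $s$ *message points* and $4s$ other *code points* in $E$. Let $\mathcal P(E,s)$ be the space of polynomials of degree below $2s$. The message of a polynomial is its list of values at the message points. Interpolation gives two facts.

- **(R1)** Arbitrary values at $2s$ code points determine a unique polynomial.
- **(R2)** For any set of at most $s$ code points, there is a linear map sending each message to a polynomial that has this message and vanishes on the set.

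We apply this code twice. All tensor products are over $\mathbb F_2$.

**Outer code.** Put $v=h^5$, $s=v^2/4$ and $|E|=2^{m/s}$. Identify $E^s$ with $\mathbb F_2^m$, so that $\mathcal C^m=\mathcal C\otimes E^s$. An element $W\in\mathcal C\otimes\mathcal P(E,s)$ consists of one polynomial for each basis vector of $\mathcal C$. It has:

- a message in $\mathcal C^m$;
- a value $W(x)\in\mathcal C\otimes E$ at each of the $v^2$ code points $x$;
- an **encoded slice** $\varphi_\rho(W)\in F^3\otimes\mathcal P(E,s)$ for each $\rho$.

The map $\varphi_\rho$ acts on the first tensor factor, so it commutes with evaluation and with taking messages.

**Inner code.** Put $\nu=um/s=4h^{50}$. Write $W(x)$ linearly as $\nu$ bits, padding with zeros. Choose any polynomial in $\mathcal P(F,\nu)$ with these bits as its message, and write its $4\nu$ code symbols in binary. We call the result a **block** representing $W(x)$. By (R1), distinct blocks differ in at least $2\nu$ positions.

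A **proof** is a pair $\omega=(W,z)$, where $z$ concatenates one block representing $W(x)$ for each code point $x$. Proofs form an $\mathbb F_2$-vector space. The length of $z$ is
$$\ell=4\nu v^2\log q\le h^{61}.$$

**Bundles.** Identify the outer code points with the plane $\mathbb F_v^2$. A **bundle** is one of the $v^2$ nonvertical lines. Its value in a proof is the list of its $v$ blocks. The points of a random bundle are pairwise independent, each uniform on its vertical line. Chebyshev's inequality gives:

- **(B)** A set of at least $\delta v^2$ code points is missed by at most a fraction $1/(\delta v)$ of the bundles.

A **query** consists of a generic pattern, an ordered list of $c$ bundles, and at most $\nu$ positions of $z$. Its **answer** consists of the corresponding encoded slices, bundle values and bits. An answer is **valid** if it arises from some proof and the messages of its encoded slices are accepted.

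An encoded slice has $6m\log q=O(b)$ bits, and a bundle value has $4\nu v\log q\le b$ bits. So answers have $O(b)$ bits. Whether an answer arises from a proof is a question of linear algebra. Hence the valid answers to a query can be listed in time $2^{O(b)}$.

**Lemma 6.** In the YES case, there is a random proof whose answer to every query is uniform over that query's valid answers.

*Proof.* Choose the message as in Lemma 5(b), and then a uniform proof with this message. Fix a query and let $\operatorname{ans}$ be its linear answer map. Let $\Omega_0$ be the space of proofs with zero message. Let $\Omega_1\supseteq\Omega_0$ be the space of proofs whose message has zero slices on the pattern. We claim that $\operatorname{ans}(\Omega_0)=\operatorname{ans}(\Omega_1)$.

Take $\omega\in\Omega_1$ with message $M$. The queried bundles contain at most $cv\le s$ code points. Apply the map of (R2) for these points to the second tensor factor of $M$, obtaining $W'$. Then $W'$ vanishes on the queried bundles. Its queried encoded slices also vanish, because the corresponding slices of $M$ do.

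Use zero blocks on the queried bundles. Elsewhere, use (R2) for the inner code to choose blocks whose queried bits are zero. This gives a proof $\omega'$ with message $M$ and answer zero. Then $\omega-\omega'\in\Omega_0$ has the same answer as $\omega$, proving the claim.

Thus, given the message, the answer is uniform over a coset of $\operatorname{ans}(\Omega_1)$. This coset consists of all answers of proofs with the same message slices on the pattern. The cosets have equal size, and Lemma 5(b) makes the accepted ones equally likely. ∎

## 6. The anchor graph

Put
$$\sigma=h^{-11},\quad t=h^{49},\quad K=h^{36},\quad X=e^{\sigma t}=\exp(h^{38}),\quad p=X^{-1/(2K)}.$$

A **literal** is a pair $(i,\beta)\in[\ell]\times\{0,1\}$. It is true under $z$ if $z_i=\beta$, and its opposite is $(i,1-\beta)$.

Keep each ordered $t$-tuple of literals independently with probability $X/\ell^t$. The kept tuples are the **anchors**. An anchor is true under $z$ if all its literals are. It **avoids** $B\subseteq[\ell]$ if it uses no position in $B$.

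Two tuples **conflict** if one contains the opposite of a literal of the other. For each pair of distinct tuples, toss an independent coin with success probability $p$. Two anchors are adjacent if they do not conflict and their coin succeeds. This graph can be built in time $2^{O(b)}$.

**Lemma 7.** With high probability, all of the following hold.

- **(A1)** For every $z$, every $0\le j<K$, and any $j$ distinct anchors true under $z$, the number of anchors true under $z$ and adjacent to all of them is $(1\pm\frac1{10K})Xp^j$.
- **(A2)** Every set of at most $L$ anchors contains at most $wL(24K)^w$ ordered $w$-cliques.
- **(A3)** For every $B\subseteq[\ell]$ with $|B|\ge5\sigma\ell$, every set of at most $L$ anchors avoiding $B$ contains at most $wL(K/h)^w$ ordered $w$-cliques.

*Proof.* For (A1), fix $z$ and $j$ tuples true under it. The number of other true tuples that are kept and whose $j$ coins succeed is binomial, with mean $(1-j/\ell^t)Xp^j\ge\sqrt X/2$. The failure probability is $\exp(-\Omega(\sqrt X/K^2))$. A union bound over at most $K2^\ell\ell^{tK}$ choices proves (A1).

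*Anchors are spread out.* Put $K_0=2h^{23}$, so that $X^{K_0}\ge e^{2\ell}$. With high probability,

> (∗) any $K_0$ anchors together contain more than $(1-2\sigma)\ell$ distinct literals.

Indeed, a union bound over sets of literals bounds the failure probability by
$$4^\ell\bigl(X(1-2\sigma)^t\bigr)^{K_0}\le4^\ell X^{-K_0}=o(1).$$

*Reduction to minimum degree.* Suppose every nonempty subgraph of a graph on at most $L$ vertices has a vertex of degree below $\Delta$. Deleting such vertices one at a time shows that there are at most $wL\Delta^{w-1}$ ordered $w$-cliques. So it suffices to exclude subgraphs on $j\le L$ anchors with minimum degree at least $\Delta$. For (A2) we take $\Delta=24K$. For (A3) we take $\Delta=K/h$ and require the anchors to avoid $B$. In both cases $\Delta\ge8K_0/\sigma$.

In such a subgraph, sample vertices at rate $\sigma/2$. By the Chernoff and Markov inequalities, there is a set $S$ of at most $\sigma j$ vertices in which every vertex has at least $K_0$ neighbours.

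A *template* on $[j]$ specifies a set $S$ of size at most $\sigma j$ and, for each vertex, a list of $\Delta$ distinct other vertices, the first $K_0$ of which lie in $S$. There are at most $(2L^\Delta)^j\le X^j$ templates. Each lists at least $\Delta j/2$ unordered pairs.

A *realization* of a template assigns distinct $t$-tuples to its vertices so that no listed pair conflicts, and the first $K_0$ tuples on each list together contain more than $(1-2\sigma)\ell$ literals. It *occurs* if all its tuples are kept and all listed coins succeed. Given (∗), a forbidden subgraph yields a realization that occurs.

*Proof of (A2).* Assign tuples to $S$ first, with at most $(2\ell)^t$ choices each. Every other vertex must omit the opposites of more than $(1-2\sigma)\ell$ already specified literals. It therefore has at most $((1+2\sigma)\ell)^t$ choices. For one template, the expected number of realizations that occur is at most
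$$2^{\sigma tj}\,(1+2\sigma)^{tj}\,X^j\,p^{12Kj}\le X^jX^{2j}X^jX^{-6j}=X^{-2j}.$$
Summing over templates and over $j$ gives $o(1)$.

*Proof of (A3).* Fix $B$. A vertex outside $S$ must now also omit the $2|B|$ literals on $B$. These differ from the literals already excluded, because its neighbours avoid $B$. At most $(1-8\sigma)\ell$ literals remain. Ignoring the coins, the expectation for one template is at most
$$2^{\sigma tj}\,(1-8\sigma)^{t(1-\sigma)j}\,X^j\le X^{-5j}.$$
There are at most $X^j$ templates. Since $j>K_0$, there are at most $2^\ell\le X^j$ choices of $B$. The sum is again $o(1)$. ∎

## 7. Proof of Theorem 4

Assume the conclusions of Lemma 7. The set $V$ has three kinds of vertices:

- a slice index with any value in $F^3\otimes\mathcal P(E,s)$;
- a bundle with any list of $v$ blocks;
- an anchor.

A generic pattern, an ordered list of $c$ bundles and an ordered $w$-clique of anchors define a query. Its positions are those used by the anchors, and there are at most $wt\le\nu$ of them. For each valid answer whose bits make all $w$ anchors true, create an **edge**. It consists of the $20d$ slice vertices and $c$ bundle vertices given by the answer, together with the $w$ anchors. An edge is determined by its ordered list of vertices. Different lists with the same underlying set count as different edges.

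The **weight** of an edge is the reciprocal of the number of valid answers to its query. Weights lie between $2^{-O(b)}$ and 1. Divide the edges into $O(b)$ classes, within each of which weights differ by a factor of at most two. Output the class $\mathcal F$ of largest total weight, together with
$$D=Y/h^{58},\qquad\text{where } Y=u^{20d}v^{2c}K^w.$$
The construction takes time $2^{O(b)}$.

### The YES case

Choose $\omega=(W,z)$ as in Lemma 6. Then choose a uniform ordered $K$-clique of anchors true under $z$; one exists by (A1). Let $U$ consist of this clique and all slice and bundle vertices of $\omega$. Then $|U|\le K+20u+v^2\le r$.

Say that an edge *agrees* with $\omega$ if its answer is the answer of $\omega$. By Lemma 6, this happens with probability equal to its weight. Put $A=X^wp^{\binom w2}$. By (A1), every $z$ makes at least $0.9A$ ordered $w$-cliques true. All answers of $\omega$ are valid. So the total weight of all edges, which is the expected number that agree with $\omega$, is at least $0.45\,u^{20d}v^{2c}A$. Each edge of $\mathcal F$ therefore has weight
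$$\Omega\!\left(\frac{u^{20d}v^{2c}A}{b\,|\mathcal F|}\right).$$

Fix an edge and a proof with which it agrees. By (A1), there are at most $e^{0.1}X^Kp^{\binom K2}$ ordered true $K$-cliques. The number containing the edge's anchors is at least
$$K(K-1)\cdots(K-w+1)\cdot0.9\,X^{K-w}p^{\binom K2-\binom w2}.$$
So the chosen clique contains these anchors with probability at least $K^w/(2A)$.

Multiplying, each edge of $\mathcal F$ lies in $U$ with probability $\Omega(Y/(b|\mathcal F|))$. This is at least $D/|\mathcal F|$, since $b=o(h^{58})$. As $\mathcal F$ is nonempty, it follows that $|\mathcal F|\ge D$.

### The NO case

Fix $U\subseteq V$ with $|U|\le L$. We count the edges inside $U$, over all classes.

At most $Lv$ pairs (code point, block) occur in the bundle vertices of $U$. Call an anchor clique **separating** if, for any two distinct blocks occurring at the same code point, it uses a position where they differ.

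**Type 1: the anchor clique is not separating.** Two distinct blocks differ on at least $2\nu\ge5\sigma\ell$ positions. So (A3) applies to each of the at most $(Lv)^2$ pairs of blocks. The other vertices of the edge can be chosen in at most $L^{20d+c}$ ways. The number of these edges is at most
$$N_1=(Lv)^2\cdot wL(K/h)^w\cdot L^{20d+c}.$$

Now fix a separating ordered clique in $U$. By (A2), there are at most $wL(24K)^w$ choices. At each code point $x$, at most one block occurring there in $U$ is consistent with the clique's literals. If there is one, let $\gamma(x)\in\mathcal C\otimes E$ be the value it represents. In an edge with this clique, each bundle vertex is thus determined by its line.

A slice vertex $(\rho,f)\in U$ *matches* at $x$ if $\gamma(x)$ is defined and $\varphi_\rho(\gamma(x))=f(x)$. Put $\delta=1/(40u)$. Call the vertex **good** if it matches at all but at most $\delta v^2$ code points.

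**Type 2: some slice vertex of the edge is not good.** The edge's answer is valid, so this vertex matches at every point of every bundle of the edge. By (B), at most a fraction $1/(\delta v)\le1/h$ of the lines allow this. Choosing the slice vertices first, the number of these edges is at most
$$N_2=wL(24K)^w\cdot L^{20d}\cdot(v^2/h)^c.$$

**Type 3: all slice vertices of the edge are good.** Two good vertices with the same index agree on at least $v^2/2=2s$ code points, so they coincide by (R1). Hence there are at most $20u$ good vertices. They all match simultaneously on at least $(1-20u\delta)v^2=2s$ code points.

Interpolate $\gamma$ on $2s$ such points to obtain $W\in\mathcal C\otimes\mathcal P(E,s)$. By (R1), every good vertex is an encoded slice of $W$. The pattern of the edge therefore determines its slice vertices, and the message of $W$ must be accepted on this pattern. By Lemma 5(a), the number of these edges is at most
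$$N_3=wL(24K)^w\cdot(2/h)^du^{20d}\cdot v^{2c}.$$

Dividing by $Y$ gives
$$\frac{N_1}Y=O\bigl(L^{20d+c+3}h^{10-w}\bigr),\qquad\frac{N_2}Y=O\bigl(L^{20d+1}h^{-c}\bigr),\qquad\frac{N_3}Y=O\bigl(Lh^{-d}\bigr).$$
By the choice of $d$, $c$ and $w$, each is $O(h^{-59}/L)$. Hence $N_1+N_2+N_3\le D/L$. ∎

## 8. Proof of Theorem 3

Notation in this section is independent of the preceding ones. We use the hardness of Set Cover with bounded set sizes and frequencies. It is given by Feige's reduction [20] with constant parameters; see Trevisan [21]. In vertex-cover form it reads:

> For every $\alpha$ there are constants $f,B\ge2$ such that, given an $f$-uniform hypergraph of maximum degree at most $B$ and an integer $\tau$, it is NP-hard to distinguish a minimum vertex cover of size at most $\tau$ from one of size at least $\alpha\tau$.

Uniformity is obtained by padding edges with private vertices. Let $E$ be the edge set. We may assume that $B$ is a power of two. We may also assume $\tau\le|E|\le B\tau$, since otherwise the instance is trivial.

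**Construction.** Let $s$ be a large constant perfect square. Fix a list of $s^{3/2}$ tuples in $[s]^f$ with two properties:

1. No five tuples agree on the same two coordinates.
2. For all $X_1,\dots,X_f\subseteq[s]$, the fraction of tuples $x$ with $x_i\notin X_i$ for every $i$ is at least $\prod_i(1-|X_i|/s)-1/B$.

Such a list exists. A random list fails property 1 with probability at most $f^2s^{-1/2}$. By Hoeffding's inequality, it fails property 2 with probability at most $2^{fs}\exp(-2s^{3/2}/B^2)$.

For every edge $(v_1,\dots,v_f)$ and listed tuple $x$, create the *lifted edge* $\{(v_i,x_i):i\in[f]\}$. There are $N=|E|s^{3/2}$ lifted edges. Any two lifted vertices lie together in at most $4B$ of them. Put $k=\lfloor N/(\tau s)\rfloor$, so that $\sqrt s\le k\le B\sqrt s$.

The rows of the table are the lifted edges. The columns are the members of a polynomial-size, $2f$-wise independent uniform family of functions from lifted vertices to $[B]$. An entry is 1 if the function maps every vertex of the edge to 1, and is 0 otherwise.

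For a group $\mathcal G$, let $\pi(\mathcal G)$ be the fraction of columns in which it contains a 1. For a partition, let $\Phi=\sum_{\mathcal G}|\mathcal G|\,\pi(\mathcal G)$. Each row has a fraction $B^{-f}\le1/B$ of ones. So the cost, divided by the number of columns, lies between $\Phi-N/B$ and $\Phi$.

**Small cover.** At most $\tau s$ lifted vertices cover all rows. Sort the rows by a covering vertex and cut them into groups with sizes in $[k,2k)$. There are at most $N/k\le2\tau s$ groups, and so at most $3\tau s$ pairs (group, covering vertex). Each pair contributes at most $1/B$ to that group's $\pi$. Hence $\Phi\le6k\tau s/B\le6N/B$.

**No small cover.** Fix a feasible partition and a group $\mathcal G$. Call a lifted vertex *heavy* if its degree in $\mathcal G$ exceeds $\Lambda=4fB^{f+1}$. Call an edge of $\mathcal G$ *light* if it has no heavy vertex.

Given $1\le j\le B$ heavy vertices, we can greedily choose $B^{f-1}$ edges of $\mathcal G$ through each, so that chosen edges meet only in a common assigned centre. Indeed, at most $fB^f$ vertices are ever used, and each one other than the current centre blocks at most $4B$ edges through that centre.

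Let $Z$ count the chosen edges having a 1 in a random column. Then $\mathbb EZ=j/B$ and $\mathbb EZ^2\le3\,\mathbb EZ$. Therefore
$$\pi(\mathcal G)\ge(\mathbb EZ)^2/\mathbb EZ^2\ge j/(3B).$$

If $\mathcal G$ has at least $f\Lambda B^f$ light edges, it has $B^f$ disjoint ones, and the same calculation gives $\pi(\mathcal G)\ge1/2$. Take $s$ large enough that $f\Lambda B^f\le\sqrt s/B$. Then a group with $\pi(\mathcal G)<1/3$ has at most $3B\pi(\mathcal G)$ heavy vertices and at most $|\mathcal G|/B$ light edges. The remaining groups contain at most $3\Phi$ rows in total.

Thus some set $X$ of at most $3B\Phi/k$ lifted vertices covers all but $3\Phi+N/B$ lifted edges. Select each original vertex independently, with probability equal to the fraction of its $s$ copies that lie in $X$. Then add one vertex from each uncovered edge. By property 2, the expected size of the resulting cover is at most
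$$\frac{3B\Phi}{ks}+\frac{3\Phi+N/B}{s^{3/2}}+\frac{|E|}B\le\frac{6B\Phi}{ks}+2\tau.$$
This is at least $\alpha\tau$. Since $k\tau s\ge N/2$, we get $\Phi\ge(\alpha-2)N/(12B)$. The normalized cost is then at least $(\alpha-14)N/(12B)$.

The gap is at least $(\alpha-14)/72$, and $k\le B\sqrt s$ is bounded in terms of $\alpha$. Since $\alpha$ is arbitrary, the theorem follows. ∎

## References

1. W. Du, D. Eppstein, M. T. Goodrich, G. S. Lueker. On the approximability of geometric and geographic generalization and the min-max bin covering problem. arXiv:0904.3756.
2. A. Meyerson, R. Williams. On the complexity of optimal k-anonymity. PODS 2004.
3. G. Aggarwal, T. Feder, K. Kenthapadi, R. Motwani, R. Panigrahy, D. Thomas, A. Zhu. Approximation algorithms for k-anonymity. J. Privacy Technology, 2005.
4. H. Park, K. Shim. Approximate algorithms for k-anonymity. SIGMOD 2007.
5. A. Gionis, T. Tassa. k-Anonymization with minimal loss of information. ESA 2007.
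6. P. Bonizzoni, G. Della Vedova, R. Dondi. The k-anonymity problem is hard. arXiv:0707.0421.
7. J. Blocki, R. Williams. Resolving the complexity of some data privacy problems. arXiv:1004.3811.
8. V. Chakaravarthy, V. Pandit, Y. Sabharwal. On the complexity of the k-anonymization problem. arXiv:1004.4729.
9. P. Chalermsook, M. Cygan, G. Kortsarz, B. Laekhanukit, P. Manurangsi, D. Nanongkai, L. Trevisan. From Gap-ETH to FPT-inapproximability. FOCS 2017.
10. P. Manurangsi, A. Rubinstein, T. Schramm. The Strongish Planted Clique Hypothesis and its consequences. arXiv:2011.05555.
11. P. Manurangsi. Almost-polynomial ratio ETH-hardness of approximating Densest k-Subgraph. STOC 2017; Almost-ETH version, arXiv:1611.05991v3.
12. MIT Hardness Group, J. Brunner, E. Demaine, F. Frei, T. Gomez, M. Hecher, J. Li, J. Lynch. ETH is dead, long live SH. arXiv:2611.02650.
13. S. Rashkovits. Constant-factor hardness for Densest k-Subgraph from a weighted cut gap. arXiv:2612.14509.
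14. S. Arora, C. Lund, R. Motwani, M. Sudan, M. Szegedy. Proof verification and the hardness of approximation problems. JACM, 1998.
15. E. Ben-Sasson, M. Sudan. Short PCPs with polylog query complexity. SIAM J. Comput., 2008.
16. S. Ames, C. Hazay, Y. Ishai, M. Venkitasubramaniam. Ligero: lightweight sublinear arguments without a trusted setup. CCS 2017.
17. P. Berman, G. Schnitger. On the complexity of approximating the independent set problem. Inf. Comput., 1992.
18. B. Lin. The parameterized complexity of k-Biclique. SODA 2015.
19. U. Feige, J. Kilian. Zero knowledge and the chromatic number. JCSS, 1998.
20. U. Feige. A threshold of ln n for approximating set cover. JACM, 1998.
21. L. Trevisan. Non-approximability results for optimization problems on bounded degree instances. STOC 2001.
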